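\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\PSp}{PSp}

\title{Gowers's bound for product-free sets is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gowers proved that a product-free subset of a $D$-quasirandom group has density at most $D^{-1/3}$. In particular, a product-free subset of $\PSL_2(q)$ has size $O(n^{8/9})$, where $n$ is the order of the group. We show that both exponents are best possible. When $q \equiv 1 \pmod 4$ is a cube, we construct a triangle-free Cayley graph on $\PSL_2(q)$ whose degree is of order $n^{8/9}$. The largest product-free sets previously known in these groups, due to Kedlaya, have size of order $n^{5/6}$. We also determine the size of the largest product-free set, up to a constant factor, in four further families of finite simple groups.
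\end{abstract}

\section{Introduction} \label{sec:intro}

A subset $A$ of a finite group $G$ is \emph{product-free} if there are no $a,b,c \in A$ with $ab = c$. Write $\alpha(G)$ for the largest density $|A|/|G|$ of such a set. In 1985, Babai and S\'os~\cite{BS85} asked whether $\alpha(G)$ is bounded away from zero on non-trivial groups. Gowers~\cite{G08} showed that it is not. His bound depends only on $D(G)$, the smallest dimension of a non-trivial irreducible complex representation of $G$. One calls $G$ \emph{$D$-quasirandom} if $D(G) \ge D$.

\begin{theorem}[Gowers] \label{thm:gowers}
If $A,B,C \subseteq G$ and $|A||B||C| > |G|^3/D(G)$, then $ab = c$ for some $a \in A$, $b \in B$, and $c \in C$. In particular,
\[
\alpha(G) \le D(G)^{-1/3}.
\]
\end{theorem}

\noindent
The groups $\SL_2(q)$ and $\PSL_2(q)$ are $\frac{q-1}{2}$-quasirandom and have order $n = \Theta(q^3)$, so their product-free subsets have size $O(n^{8/9})$.

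Theorem~\ref{thm:gowers} is a statement about sparse quasirandom graphs. For dense graphs, Chung, Graham, and Wilson~\cite{CGW89} proved that small discrepancy, small second eigenvalue, and correct subgraph counts are equivalent. Conlon and Zhao~\cite{CZ17}, extending work of Kohayakawa, R\"odl, and Schacht~\cite{KRS16}, showed that the first two properties remain equivalent for Cayley graphs of every density. On a quasirandom group, these two properties follow from density alone: in a Cayley graph of degree $d$ on a $D$-quasirandom group of order $n$, every eigenvalue but the first has absolute value at most $\lambda = \sqrt{nd/D}$. The simplest instance of the third property is the existence of a triangle. The expander mixing lemma supplies one as soon as $\lambda < d^2/n$, that is, as soon as $d/n > D^{-1/3}$.

This paper asks whether $D^{-1/3}$ is the true threshold. For general graphs, a construction of Alon~\cite{A94} shows that the condition $\lambda < d^2/n$ is sharp up to a constant. However, his graphs are Cayley graphs of abelian groups. For quasirandom groups, the standard lower bound comes from the following construction of Kedlaya~\cite{K97}.

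\begin{example} \label{ex:kedlaya}
Let $G$ act transitively on a set of $m \ge 2$ points. Fix a point $x$ and a set of points $T$, and let $A$ consist of those $g$ with $gx \in T$ and $gT \cap T = \emptyset$. If $a, b \in A$, then $abx \in aT$, so $ab \notin A$. For a suitable $T$ of size about $\sqrt{m}$, the set $A$ has density $\Omega(m^{-1/2})$. The action of $\PSL_2(q)$ on the projective line therefore gives product-free sets of size $\Omega(n^{5/6})$.
\end{example}

The gap between $n^{5/6}$ and $n^{8/9}$ is discussed in Kedlaya's survey~\cite{K09}, and the case of prime $q$ appears in Green's list of open problems~\cite{Gr}. A variant of Example~\ref{ex:kedlaya} shows that the three-set inequality in Theorem~\ref{thm:gowers} is tight when one of the sets has constant density, but this gives nothing more for a single set. In other settings, the cube root has turned out to be far from the truth. For the alternating groups, Eberhard~\cite{E16} proved that Kedlaya's construction is optimal up to logarithmic factors, and Keevash, Lifshitz, and Minzer~\cite{KLM24} later determined the extremal sets. For the compact groups $\mathrm{SU}(m)$, Ellis, Kindler, Lifshitz, and Minzer~\cite{EKLM24} proved a bound that decays faster than any power of $D$.

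Our main result is that, in the groups for which it was devised, Gowers's bound can be attained. We write $A^3 = \{abc : a,b,c \in A\}$. If $A$ is symmetric, that is, $A = A^{-1}$, then $1 \notin A^3$ says both that $A$ is product-free and that the Cayley graph $\Cay(G,A)$ is triangle-free.

\begin{theorem} \label{thm:main}
Let $r$ be an odd prime power and let $q = r^3$. Then $G = \SL_2(q)$ has a symmetric subset $A$ with $1 \notin A^3$ and
\[
\frac{|A|}{|G|} \ge \frac14\left(1 - \frac3r\right) q^{-1/3}.
\]
If $r \equiv 1 \pmod 4$, the same holds for $G = \PSL_2(q)$.
\end{theorem}

Together with Theorem~\ref{thm:gowers}, this settles the order of magnitude for these groups.

\begin{corollary} \label{cor:main}
Let $G$ be $\SL_2(q)$ with $q$ an odd cube, or $\PSL_2(q)$ with $q \equiv 1 \pmod 4$ a cube, and let $n = |G|$. Then the largest product-free subset of $G$ and the largest degree of a triangle-free Cayley graph on $G$ are both of order $n^{8/9}$.
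\end{corollary}

In groups of slightly larger rank, the cube root is attained without any assumption about subfields, and in every characteristic.

\begin{theorem} \label{thm:classical}
Let $r$ be a prime power and let $G$ be $\PSL_4(r)$, $\PSU_4(r)$, $\PSp_4(r)$ with $r$ even, or $\PSp_6(r)$ with $r \equiv 1 \pmod 4$. Then
\[
\alpha(G) = \Theta(1/r) = \Theta(D(G)^{-1/3}).
\]
\end{theorem}

The unitary groups come within a factor of two of Theorem~\ref{thm:gowers}.

\begin{corollary} \label{cor:allD}
As $D \to \infty$,
\[
\left(\tfrac12 - o(1)\right) D^{-1/3} \le \sup_{D(G) \ge D} \alpha(G) \le D^{-1/3}.
\]
\end{corollary}

Theorem~\ref{thm:gowers} is most often applied in the form observed by Nikolov and Pyber~\cite{NP11}: if $A$ has density greater than $D(G)^{-1/3}$, then $A^3 = G$. The sets constructed for the results above all satisfy $1 \notin A^3$, so the exponent in this statement is also optimal. In Section~\ref{sec:four}, we prove the corresponding result for products of four sets.

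Our results do not determine $\alpha(\PSL_2(p))$ for $p$ prime, and they do not improve Kedlaya's lower bound $\Omega(n^{11/14})$ for the largest product-free set in an arbitrary group of order $n$. They do show that any improvement to the exponent $8/9$ for $\PSL_2(p)$ must use a property that distinguishes prime fields from cubic extensions.

The proof of Theorem~\ref{thm:main} has three steps. We regard $\FF_q^2$ as a six-dimensional symplectic space over $\FF_r$, in which two random Lagrangian subspaces meet with probability about $1/r$. In Section~\ref{sec:signs}, we attach a sign to a pair of oriented Lagrangians that meet in a point, and show that three Lagrangians whose signs are all negative must pass through a common point. In Section~\ref{sec:cayley}, we show that triangles of this special kind can be destroyed when the graph is lifted to a Cayley graph, at the cost of about half of the edges. In Section~\ref{sec:sl2}, we count the elements of $\SL_2(q)$ that survive.

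Several of the ingredients have appeared in other contexts. The sign identities of Section~\ref{sec:signs} are instances of the classical relation between oriented Lagrangians and the Maslov index (see~\cite{LV80}), which Moorhouse and Williford~\cite{MW16} used to construct double covers of dual polar graphs. We give direct proofs. Lifting a vertex-transitive graph to a Cayley graph is a step in~\cite{CZ17}. Replacing the cliques of an incidence structure by random multipartite graphs is an idea used by Dudek and R\"odl~\cite{DR11} and by Conlon~\cite{C17}, who applied it to generalized quadrangles to build triangle-free pseudorandom graphs. Lemma~\ref{lem:lift} is a version of this idea that preserves the group action. Finally, Murphy and Petridis~\cite{MP19} used cubic extensions to construct examples for the Erd\H{o}s--Falconer distance problem.

\section{Lagrangians and signs} \label{sec:signs}

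Let $r$ be an odd prime power and let $\chi \colon \FF_r^* \to \{\pm 1\}$ be the quadratic character. Let $V$ be a vector space of dimension $2j$ over $\FF_r$ with a non-degenerate alternating form $\omega$. We need $j = 3$ for Theorem~\ref{thm:main} and $j = 2$ for Section~\ref{sec:four}.

A \emph{point} is a one-dimensional subspace of $V$. A \emph{Lagrangian} is a subspace $L$ with $L = L^\perp$, or equivalently a $j$-dimensional subspace on which $\omega$ vanishes. An \emph{oriented Lagrangian} is a Lagrangian $L$ together with a non-zero element $\ell \in \bigwedge^j L$, where $\ell$ is identified with $t^2\ell$ for all $t \in \FF_r^*$. Thus each Lagrangian has two orientations. We denote oriented Lagrangians by $\ell, m, \dots$ and the underlying subspaces by $L, M, \dots$.

Suppose that $L \cap M$ is a point $\ang{x}$. Choose $u_h \in L$ and $v_i \in M$ with
\[
\ell = x \wedge u_1 \wedge \dots \wedge u_{j-1}
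\quad\text{and}\quad
m = x \wedge v_1 \wedge \dots \wedge v_{j-1},
\]
and define the \emph{sign} of the pair $(\ell,m)$ by
\begin{equation} \label{eq:sign}
s(\ell,m) := \chi\Bigl( - \det \bigl(\omega(u_h,v_i)\bigr)_{1 \le h,i \le j-1} \Bigr).
\end{equation}

To see that this makes sense, note that $\omega$ induces a pairing between $L/\ang{x}$ and $M/\ang{x}$. This pairing is non-degenerate, since a vector of $L$ that is orthogonal to $M$ lies in $L \cap M^\perp = \ang{x}$. Hence the determinant is non-zero. Once $x$ and representatives for $\ell$ and $m$ are fixed, the products $u_1 \wedge \dots \wedge u_{j-1}$ and $v_1 \wedge \dots \wedge v_{j-1}$ are determined in the top exterior powers of $L/\ang{x}$ and $M/\ang{x}$, and they determine the determinant. Replacing $x$ by $tx$ multiplies it by $t^{-2}$, while multiplying $\ell$ or $m$ by $t$ multiplies it by $t$. So $s(\ell,m)$ is well defined, and it changes sign when either orientation is reversed.

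It is clear that $s(g\ell, gm) = s(\ell,m)$ for every $g$ in the symplectic group $\Symp(V)$. Exchanging $\ell$ and $m$ transposes and negates the matrix in \eqref{eq:sign}, so $s(\ell,m) = s(m,\ell)$ when $j = 3$. The following identity is the key to the construction.

\begin{lemma} \label{lem:triangle}
Let $j = 3$ and let $\ell_1,\ell_2,\ell_3$ be oriented Lagrangians, any two of which meet in a point. If $L_1 \cap L_2 \cap L_3 = 0$, then
\[
s(\ell_1,\ell_2)\, s(\ell_2,\ell_3)\, s(\ell_3,\ell_1) = 1.
\]
\end{lemma}

\begin{proof}
We take indices modulo $3$. Let $x_i$ span $L_{i+1} \cap L_{i+2}$. The three points $\ang{x_i}$ are distinct, as otherwise the three Lagrangians would have a common point. Since $L_i$ contains $x_{i+1}$ and $x_{i+2}$, the vectors $x_1,x_2,x_3$ are pairwise orthogonal, and there is $y_i \in L_i$ with
\[
\ell_i = x_{i+1} \wedge x_{i+2} \wedge y_i.
\]
Put $t_i = \omega(x_i,y_i)$. The common point of $L_i$ and $L_{i+1}$ is $\ang{x_{i+2}}$, and
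\[
\ell_i = x_{i+2} \wedge y_i \wedge x_{i+1},
\qquad
\ell_{i+1} = x_{i+2} \wedge x_i \wedge y_{i+1}.
\]
The determinant in \eqref{eq:sign} is therefore
\[
\det \begin{pmatrix} \omega(y_i,x_i) & \omega(y_i,y_{i+1}) \\ \omega(x_{i+1},x_i) & \omega(x_{i+1},y_{i+1}) \end{pmatrix}
= \det \begin{pmatrix} -t_i & \omega(y_i,y_{i+1}) \\ 0 & t_{i+1} \end{pmatrix}
= -t_i t_{i+1}.
\]
It follows that each $t_i$ is non-zero and that $s(\ell_i,\ell_{i+1}) = \chi(t_i t_{i+1})$. The product of the three signs is $\chi(t_1t_2t_3)^2 = 1$.
\end{proof}

For $j = 3$, let $\Gamma(V)$ be the graph whose vertices are the oriented Lagrangians, with $\ell$ and $m$ adjacent if $L \cap M$ is a point and $s(\ell,m) = -1$. The group $\Symp(V)$ acts on $\Gamma(V)$ by automorphisms. Label the edge $\{\ell,m\}$ with the point $L \cap M$. Since $(-1)^3 \ne 1$, Lemma~\ref{lem:triangle} has the following consequence.

\begin{corollary} \label{cor:concurrent}
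The three edges of any triangle in $\Gamma(V)$ have the same label.
\end{corollary}

\section{Cayley graphs} \label{sec:cayley}

Let a finite group $G$ act by automorphisms on a finite graph $\Gamma$. A \emph{labeling} of $\Gamma$ is a map $\pi$ from the edge set of $\Gamma$ to a finite set on which $G$ acts, such that $\pi(ge) = g\pi(e)$ for every $g \in G$ and every edge $e$. The next lemma turns a graph with the property in Corollary~\ref{cor:concurrent} into a triangle-free Cayley graph. We use it with $k = 1$, except in the case of $\PSL_4(r)$.

\begin{lemma} \label{lem:lift}
Let $\pi_1, \dots, \pi_k$ be labelings of $\Gamma$ such that, for each triangle, some $\pi_i$ is constant on its three edges. Fix a vertex $v$. Let $S$ be the set of $g \in G$ for which $gv$ is adjacent to $v$, and let $E$ be the set of $g \in G$ that fix $\pi_i(e)$ for some $i$ and some edge $e$ containing $v$. Then there is a symmetric set $A \subseteq S$ with
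\[
1 \notin A^3 \quad\text{and}\quad |A| \ge 2^{-k} \bigl(|S| - |E|\bigr).
\]
\end{lemma}

\begin{proof}
The set $S$ is symmetric. For $g \in S$, write $y_i(g) = \pi_i(\{v,gv\})$, so that $y_i(g^{-1}) = g^{-1} y_i(g)$. For each $i$, let $c_i$ be a uniformly random $2$-coloring of the target set of $\pi_i$, with the $k$ colorings chosen independently. Define
\[
A = \bigl\{ g \in S : c_i(y_i(g)) \ne c_i(y_i(g^{-1})) \text{ for all } i \bigr\}.
\]
This set is symmetric. If $g \in S \setminus E$, then $y_i(g) \ne y_i(g^{-1})$ for all $i$, so $g \in A$ with probability $2^{-k}$. We may therefore fix colorings for which $A$ has the required size.

Suppose that $a_1a_2a_3 = 1$ with $a_1,a_2,a_3 \in A$, and put $h_0 = 1$, $h_1 = a_1$, and $h_2 = a_1a_2$. Then $h_t^{-1}h_u \in A$ whenever $t \ne u$, so $h_0v$, $h_1v$, and $h_2v$ form a triangle in $\Gamma$. Choose $i$ such that $\pi_i$ takes a single value $y$ on the edges of this triangle. For $t \ne u$, we have
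\[
y_i(h_t^{-1}h_u) = h_t^{-1} \pi_i(\{h_tv, h_uv\}) = h_t^{-1} y,
\]
and likewise $y_i(h_u^{-1}h_t) = h_u^{-1}y$. As $h_t^{-1}h_u \in A$, these two labels have different colors. Thus $c_i$ gives three different colors to $h_0^{-1}y$, $h_1^{-1}y$, and $h_2^{-1}y$, which is impossible.
\end{proof}

\section{The groups $\SL_2(q)$} \label{sec:sl2}

Let $q = r^j$, where $r$ is odd and $j \in \{2,3\}$, and let $\Tr \colon \FF_q \to \FF_r$ be the trace. We view $V = \FF_q^2$ as a space of dimension $2j$ over $\FF_r$, with the non-degenerate alternating form
\[
\omega\bigl((x,y),(x',y')\bigr) = \Tr(xy' - x'y).
\]
This embeds $\SL_2(q)$ in $\Symp(V)$. Points, Lagrangians, and exterior powers are always taken over $\FF_r$.

The group $\SL_2(q)$ is transitive on non-zero vectors, with stabilizers of order $q$. Hence, for any points $P$ and $P'$,
\begin{equation} \label{eq:points}
|\{g \in \SL_2(q) : gP = P'\}| = (r-1)q.
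\end{equation}

Let $\kappa_1, \dots, \kappa_{j-1}$ be a basis for the kernel $K$ of the trace, and put $k_i = (0,\kappa_i)$. The subspace $L = \FF_r \times K$ is a Lagrangian, and we orient it by
\[
\ell = (1,0) \wedge k_1 \wedge \dots \wedge k_{j-1}.
\]
The next lemma shows that a random element of $\SL_2(q)$ has a chance of order $1/r$ of moving $L$ to a Lagrangian that meets it with a prescribed sign.

\begin{lemma} \label{lem:count}
For each $\epsilon \in \{\pm1\}$, there are at least $\frac12 (r-1)^2 r^{3j-3}$ elements $g \in \SL_2(q)$ such that $L \cap gL$ is a point and $s(\ell,g\ell) = \epsilon$.
\end{lemma}

\begin{proof}
Consider the matrices $g = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \in \SL_2(q)$ with $b \ne 0$. They are parametrized by the triples $(a,b,d) \in \FF_q \times \FF_q^* \times \FF_q$. Put
\[
X = \Tr(a/b), \qquad Y = \Tr(d/b), \qquad Z = \Tr(1/b).
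\]
Since $ad - bc = 1$, the matrix $g$ maps $(x,y)$ to $(x',y')$ if and only if
\[
y = \frac{x' - ax}{b} \quad\text{and}\quad y' = \frac{dx' - x}{b}.
\]
In this case, both vectors lie in $L$ exactly when $x,x' \in \FF_r$ and
\begin{equation} \label{eq:system}
Zx' - Xx = 0, \qquad Yx' - Zx = 0.
\end{equation}
So $L \cap gL$ is isomorphic to the space of solutions $(x,x') \in \FF_r^2$ of \eqref{eq:system}.

Suppose that $XY = Z^2 \ne 0$. Then the solutions are the multiples of $(Z,X)$. Hence $L \cap gL$ is a point $\ang{w}$, where $w = gv$ with $v \in L$, and the first coordinates of $v$ and $w$ are $Z$ and $X$, respectively. It follows that
\[
\ell = X^{-1}\, w \wedge k_1 \wedge \dots \wedge k_{j-1} = Z^{-1}\, v \wedge k_1 \wedge \dots \wedge k_{j-1},
\]
and so
\[
g\ell = Z^{-1}\, w \wedge gk_1 \wedge \dots \wedge gk_{j-1}.
\]
We have $gk_i = (b\kappa_i, d\kappa_i)$, so $\omega(k_h, gk_i) = -\Tr(b\kappa_h\kappa_i)$. Therefore
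\begin{equation} \label{eq:explicit}
s(\ell,g\ell) = \chi\Bigl( -(XZ)^{-1} \det\bigl(-\Tr(b\kappa_h\kappa_i)\bigr)_{h,i} \Bigr).
\end{equation}
The right-hand side is $\chi(X)$ times a sign that depends only on $b$.

There are $(r-1)r^{j-1}$ choices of $b$ with $Z \ne 0$. For each of them, $(r-1)/2$ values of $X \in \FF_r^*$ give the sign $\epsilon$, and each of these determines $Y = Z^2/X$. There are then $r^{j-1}$ choices for $a$ and $r^{j-1}$ choices for $d$. Multiplying these numbers gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $j = 3$ and $G = \SL_2(q)$. By Corollary~\ref{cor:concurrent}, we may apply Lemma~\ref{lem:lift} to the action of $G$ on $\Gamma(V)$, with $k = 1$ and base vertex $\ell$. Lemma~\ref{lem:count} gives
\[
|S| \ge \tfrac12 (r-1)^2 r^6.
\]
Each element of $E$ fixes one of the $(q-1)/(r-1)$ points of $L$, so \eqref{eq:points} gives $|E| \le q(q-1) < r^6$. Since $|G| < r^9$, we obtain a symmetric set $A$ with $1 \notin A^3$ and
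\[
\frac{|A|}{|G|} \ge \frac{1}{2r^9}\left(\frac{(r-1)^2r^6}{2} - r^6\right) = \frac{r^2 - 2r - 1}{4r^3} \ge \frac{1}{4r}\left(1 - \frac3r\right).
\]

Now suppose that $r \equiv 1 \pmod 4$. Then $-1$ is a square in $\FF_r$, so the matrix $-I$ fixes every oriented Lagrangian, as well as every point. Hence $\PSL_2(q)$ acts on $\Gamma(V)$ and on its labels. The sets $S$ and $E$ for this action have the same densities as before, so Lemma~\ref{lem:lift} gives the same bound.
\end{proof}

\begin{remark}
For $j = 3$, formula \eqref{eq:explicit} can be simplified. The bilinear form $(\kappa,\kappa') \mapsto \Tr(b\kappa\kappa')$ on $\FF_q$ has determinant $N(b)$ up to squares, where $N$ is the norm to $\FF_r$. With respect to this form, $K$ is the orthogonal complement of $1/b$, whose pairing with itself is $Z$. So the determinant in \eqref{eq:explicit} equals $N(b)Z$ up to squares, and $s(\ell,g\ell) = \chi(N(-bX))$. The matrices counted in the proof of Theorem~\ref{thm:main} are therefore those for which
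\[
\Tr(a/b)\Tr(d/b) = \Tr(1/b)^2 \ne 0 \quad\text{and}\quad -b\Tr(a/b) \text{ is a non-square in } \FF_q.
\]
\end{remark}

\section{Classical groups} \label{sec:classical}

We now prove Theorem~\ref{thm:classical} and Corollary~\ref{cor:allD}. The only new input is the following set of bounds of Landazuri and Seitz~\cite{LS74}, each of which holds with finitely many exceptions:
\begin{equation} \label{eq:LS}
\begin{aligned}
D(\PSL_4(r)) &\ge r^3 - 1, &\qquad D(\PSp_4(r)) &\ge \tfrac12 r(r-1)^2 &&\text{for $r$ even},\\
D(\PSU_4(r)) &\ge \frac{r^4-1}{r+1}, &\qquad D(\PSp_6(r)) &\ge \tfrac12 (r^3-1) &&\text{for $r$ odd}.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We may assume that $r$ is large. By Theorem~\ref{thm:gowers} and \eqref{eq:LS}, we have $\alpha(G) \le D(G)^{-1/3} = O(1/r)$. It remains to find a product-free set of density $\Omega(1/r)$.

In each case, we apply Lemma~\ref{lem:lift} to a graph for which $G$ is transitive on the vertices and on the target set of each labeling. The density of $S$ is then the degree divided by the number of vertices. Each labeling contributes to the density of $E$ at most the proportion of its target set that appears on the edges at $v$.

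For $\PSp_6(r)$, we use the graph $\Gamma(V)$ of Section~\ref{sec:signs}. The group acts on it because $r \equiv 1 \pmod 4$. The action is transitive because $\Symp(V)$ is transitive on Lagrangians and the stabilizer of $L$ induces all of $\mathrm{GL}(L)$. There are $(r+1)(r^2+1)(r^3+1)$ Lagrangians, of which $r^3(r^2+r+1)$ meet a given one in a point. Each of the latter has exactly one orientation adjacent to $v$.

For $\PSL_4(r)$, the vertices are the lines of projective three-space over $\FF_r$, and two distinct lines are adjacent if they meet. We label an edge both by the point where its lines meet and by the plane that they span. Three pairwise intersecting lines are concurrent or coplanar, so Lemma~\ref{lem:lift} applies with $k = 2$. A line contains $r+1$ of the $(r+1)(r^2+1)$ points, and lies in the same proportion of the planes.

For $\PSp_4(r)$ and $\PSU_4(r)$, the vertices are the totally isotropic lines of projective three-space over $\FF_r$ and $\FF_{r^2}$, respectively. Again, two distinct lines are adjacent if they meet, and we label the edge by their common point. Three pairwise intersecting totally isotropic lines that were not concurrent would span a totally isotropic plane, and there is no such plane. So Lemma~\ref{lem:lift} applies with $k = 1$. In both cases, every isotropic point lies on $r+1$ totally isotropic lines. In the symplectic case, such a line contains $r+1$ of the $(r+1)(r^2+1)$ points. In the unitary case, it contains $r^2+1$ of the $(r^2+1)(r^3+1)$ isotropic points.

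The table collects these counts, and its last column gives the resulting lower bound on $|A|/|G|$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c}
G & \text{vertices} & \text{degree} & k & |E|/|G| \le & |A|/|G| \ge \\ \hline
\PSp_6(r) & 2(r+1)(r^2+1)(r^3+1) & r^3(r^2+r+1) & 1 & 1/(r^3+1) & (\frac14 - o(1))/r \\
\PSL_4(r) & (r^2+1)(r^2+r+1) & r(r+1)^2 & 2 & 2/(r^2+1) & (\frac14 - o(1))/r \\
\PSp_4(r) & (r+1)(r^2+1) & r(r+1) & 1 & 1/(r^2+1) & (\frac12 - o(1))/r \\
\PSU_4(r) & (r+1)(r^3+1) & r(r^2+1) & 1 & 1/(r^3+1) & (\frac12 - o(1))/r
\end{array}
\]
In every case, $A$ is symmetric and $1 \notin A^3$, so $A$ is product-free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allD}]
The upper bound is Theorem~\ref{thm:gowers}. For the lower bound, let $r$ be the least prime with $(r-1)^3 \ge D$, so that $r = (1+o(1))D^{1/3}$ by the prime number theorem. For large $D$, the group $\PSU_4(r)$ is $D$-quasirandom by \eqref{eq:LS}, and the last row of the table gives a product-free set of density at least $(\frac12 - o(1))/r$.
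\end{proof}

\section{Fourfold analogues} \label{sec:four}

Babai, Nikolov, and Pyber~\cite{BNP08} extended Theorem~\ref{thm:gowers} to longer products. For four sets, their result says that $A_1A_2A_3A_4 = G$ whenever the product of the four densities exceeds $D(G)^{-2}$. In particular, it is enough for each set to have density greater than $D(G)^{-1/2}$. Using quadratic extensions in place of cubic ones, we show that this exponent is sharp as well.

\begin{theorem} \label{thm:four}
Let $q$ be the square of an odd prime power. Then $\PSL_2(q)$ has subsets $A_+$ and $A_-$, each of density at least $(\frac18 - o(1))q^{-1/2}$, such that $1 \notin A_+A_+A_+A_-$.
\end{theorem}

The role of Lemma~\ref{lem:triangle} is played by an identity for quadrangles.

\begin{lemma} \label{lem:quadrangle}
Let $j = 2$ and let $\ell_1,\dots,\ell_4$ be oriented Lagrangians, indexed modulo $4$. Suppose that $L_i \cap L_{i+1}$ is a point $\ang{x_i}$ and that $\ang{x_{i-1}} \ne \ang{x_i}$ for each $i$. Then $\prod_{i=1}^4 s(\ell_i,\ell_{i+1}) = 1$.
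\end{lemma}

\begin{proof}
Write $\ell_i = t_i\, x_{i-1} \wedge x_i$ with $t_i \in \FF_r^*$. Then $\ell_i = x_i \wedge (-t_ix_{i-1})$ and $\ell_{i+1} = x_i \wedge (t_{i+1}x_{i+1})$, so
\[
s(\ell_i,\ell_{i+1}) = \chi\bigl(t_it_{i+1}\,\omega(x_{i-1},x_{i+1})\bigr).
\]
The product of the four arguments of $\chi$ is the square of $t_1t_2t_3t_4\,\omega(x_1,x_3)\,\omega(x_2,x_4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Write $q = r^2$ and use the notation of Section~\ref{sec:sl2} with $j = 2$. Color each of the $r+1$ points of $L$ red or blue, independently and uniformly at random. Let $A_\pm$ be the set of $g \in \SL_2(q)$ such that $L \cap gL$ is a red point, $L \cap g^{-1}L$ is a blue point, and $s(\ell,g\ell) = \pm1$.

Note that $g$ maps $L \cap g^{-1}L$ to $L \cap gL$. By \eqref{eq:points}, fewer than $r^4$ elements fix a point of $L$. Lemma~\ref{lem:count} therefore shows that each of $|A_+|$ and $|A_-|$ has expectation at least $(\frac18 - o(1))r^5$. By \eqref{eq:points} again, recoloring one point changes $|A_\pm|$ by at most $2(r+1)(r-1)q < 2r^4$. The Efron--Stein inequality then gives $\operatorname{Var}|A_\pm| = O(r^9)$. By Chebyshev's inequality, we may fix a coloring for which both sets have size at least $(\frac18 - o(1))r^5$, and hence density at least $(\frac18 - o(1))/r$.

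Since $j = 2$, the matrix $-I$ fixes every point and every oriented Lagrangian. So $A_+$ and $A_-$ are closed under negation, and it is enough to rule out $g_1g_2g_3g_4 = 1$ in $\SL_2(q)$ with $g_1,g_2,g_3 \in A_+$ and $g_4 \in A_-$. Given such a relation, put $h_i = g_1 \cdots g_i$ and $\ell_i = h_i\ell$, with indices modulo $4$. Then
\[
h_i^{-1}(L_{i-1} \cap L_i) = L \cap g_i^{-1}L
\quad\text{and}\quad
h_i^{-1}(L_i \cap L_{i+1}) = L \cap g_{i+1}L.
\]
The first of these points is blue and the second is red, so they are distinct and Lemma~\ref{lem:quadrangle} applies. But $s(\ell_{i-1},\ell_i) = s(\ell,g_i\ell)$, so the product of the four signs is $-1$, a contradiction.
\end{proof}

\end{document}
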